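# Long MDS codes in characteristic two are Reed–Solomon codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be a power of $2$. We prove that every linear $[q+1,k]$ MDS code over $\mathbb F_q$ with $5\le k\le q-4$ is a generalized Reed–Solomon code. Equivalently, every $(q+1)$-arc in $\mathrm{PG}(k-1,q)$ is a normal rational curve. This settles Segre's uniqueness problem for even $q$ in these dimensions, and it proves the even case of a conjecture of Ball and Lavrauw. We also prove stability: if $\varepsilon q\le k\le(\frac12-\varepsilon)q$ and $q$ is large, every MDS code that is not generalized Reed–Solomon falls short of length $q+1$ by a positive proportion of $q$.

## 1. Introduction

The columns of a generator matrix of an $[n,k]$ MDS code form an *arc*: $n$ vectors in $\mathbb F_q^k$, any $k$ of which are independent. The code is generalized Reed–Solomon (GRS, with the evaluation point $\infty$ allowed) exactly when the arc lies on a normal rational curve.

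Beelen, Puchinger and Rosenkilde [3] construct twisted Reed–Solomon codes that are MDS but not GRS, with lengths up to about $q/2$. They also observe that Glynn's non-GRS $[10,5]$ code over $\mathbb F_9$, which has length $q+1$, is a twisted code. Behind such constructions lies a question going back to Segre [15]: *how long can an MDS code be without being GRS?*

### Previous results

The MDS conjecture asserts that $n\le q+1$ for $4\le k\le q-3$. Ball [1] proved it for prime $q$. Chen and Huang [7] and, independently, Kumar [9] recently proved it for even $q$. Fan [8] proved it for most dimensions when $q$ is odd.

The results for even $q$ do not identify the codes that attain the bound. Ball and Lavrauw [2] conjecture that every $[q+1,k]$ MDS code with $6\le k\le q-5$ is GRS. For even $q$, up to duality, the following was known.

* For $k=3$ the extremal arcs are the ovals, many of which are not conics.
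* For $k=4$ they are the arcs $\{(1,t,t^\sigma,t^{\sigma+1})\}\cup\{(0,0,0,1)\}$, where $\sigma$ generates $\mathrm{Aut}(\mathbb F_q)$ (Casse and Glynn [5]).
* They are normal rational curves for $k=5$ (Casse and Glynn [6]) and $k=6$ (Maruta and Kaneta [11]).
* They are normal rational curves for $5\le k\lesssim\sqrt q/2$ (Storme and Thas [17], following [4]). That method also covers shorter arcs, as long as $(q+1-n)+k\lesssim\sqrt q/2$.

To my knowledge, all previous uniqueness theorems for even $q$ require $\min(k,n-k)=O(\sqrt q)$.

### New results

**Theorem 1.** *Let $q$ be even and $5\le k\le q-4$. Every $[q+1,k]$ MDS code over $\mathbb F_q$ is GRS.*

The examples above show that the range of $k$ cannot be enlarged. Together with [5], the theorem classifies all MDS codes of length $q+1$ in characteristic two, apart from ovals and their duals. In particular, Glynn's code has no analogue in characteristic two.

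**Theorem 2.** *There is an absolute constant $c>0$ such that the following holds. If $q$ is even and $5\le k\le q/2-\sqrt q$, then every $[n,k]$ MDS code over $\mathbb F_q$ with*
$$n\ \ge\ q+1-c\cdot\min\{k,\ q/2-\sqrt q-k\}$$
*is GRS. One may take $c=10^{-6}$.*

By duality the same holds with $n-k$ in place of $k$. The constant is not optimized. I do not reach the length of roughly $q/2$ suggested by the known constructions, and the method does not apply to odd $q$.

### Method and credit

We project the arc to a plane and study the space of all its *lifts*. The interpolation property in Lemma 3 is essentially that of Chen and Huang. According to their account, a space of lifts is also used by Kumar. Both of those proofs rest on a dimension bound obtained from the unimodality of Gorenstein Hilbert functions.

The new tool here is an alternating form on the lifts whose entries are polynomials of degree $q/2$. Its Pfaffians give a short proof of the dimension bound. They also determine the structure at equality and near equality, which is what the two theorems need.

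## 2. Conventions and quoted results

Throughout, $q\ge16$ is even, $F=\mathbb F_q$ and $\tau=q/2$. The theorems are vacuous for smaller $q$.

Words are multiplied coordinatewise. For spaces of words $D$ and $E$, the span of all products is $DE$. For a vector $x$, the coordinatewise $s$-th power is $x^{(s)}$. If $E=\langle f,g\rangle$ and $f,g$ have no common zero, then
$$\dim\{u:uE\subseteq D\}=2\dim D-\dim DE. \tag{1}$$
Indeed, the kernel of $(c,c')\mapsto cf+c'g$ on $D\oplus D$ consists of the pairs $(ug,uf)$ with $uE\subseteq D$.

We quote three results.

**(Q1) Segre's envelope** ([16]; see [2]). Let a planar arc have $q+2-t\ge \tau+2$ points. There is a form of degree $t$ on the dual plane whose restriction to the pencil at each arc point is nonzero and vanishes exactly at the $t$ tangents through that point.

**(Q2) Projection theorem** ([15, 10]; see [2]). Let $4\le k\le q-1$. If the projections of an arc in $F^k$ from two of its points lie on normal rational curves, then so does the arc. Consequently, the arc lies on a normal rational curve if its projections from all $(k-3)$-subsets of one $(k-2)$-subset lie on conics.

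**(Q3)** Theorem 1 holds for $k=5$ [6].

We also use two standard facts. Duals of GRS codes are GRS. The evaluation points of a GRS code of dimension $k\ge2$ and length at least $k+2$ are unique up to a Möbius transformation.

## 3. Lifts of a planar arc

**Lemma 3.** *Suppose $(0,0,1)$ and the vectors $(x_j,y_j,w_j)$ form a planar arc with at least $\tau+2$ points. Then there is a binary form $W$ of degree $\tau$ with $w_j=W(x_j^2,y_j^2)$ for all $j$.*

*Proof.* Since $(x^2)^\tau=x$ on $F$, the assertion is unaffected by rescaling the vectors or by coordinate changes fixing $(0,0,1)$. So let the other points be $(1,0,0)$ and $(s,1,w_s)$ for $s\in\Sigma$, where $|\Sigma|=q-t\ge\tau$. Put $f(T)=\prod_{b\in F\setminus\Sigma}(T+b)$.

Write lines as $\mu x+\nu y+\rho w=0$. Write the envelope of (Q1) as
$$\varphi=\varphi_0(\mu,\nu)+\rho\,\varphi_1(\mu,\nu)+\cdots,$$
scaled so that $\varphi_0(1,T)=f(T)$. Put $\psi(T)=\varphi_1(1,T)$, and define $w_b=\psi(b)/f'(b)$ for $b\notin\Sigma$.

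The slopes $\mu$ of the tangents at $(s,1,w_s)$ are the roots of
$$\varphi(\mu,\mu s+w_s,1)=f(s)\mu^t+\bigl(w_sf'(s)+\psi(s)\bigr)\mu^{t-1}+\cdots.$$
By partial fractions, their sum is $\sum_{b\notin\Sigma}(w_s+w_b)/(s+b)$. The remaining finite slopes at this point are $0$ and $(w_s+w_y)/(s+y)$ for $y\in\Sigma\setminus\{s\}$. The elements of $F$ sum to zero, so
$$\sum_{y\in F\setminus\{s\}}\frac{w_s+w_y}{s+y}=0\qquad(s\in\Sigma).$$

Let $H$ be the polynomial of degree less than $q$ with $H(y)=w_y$ on $F$. The polynomial $(H(T)+H(s))/(T+s)$ has degree at most $q-2$, so its values on $F$ sum to zero. Hence $H'(s)=0$ for all $s\in\Sigma$. But $H'$ is the square of a polynomial of degree less than $\tau$, so $H'=0$. Thus $H$ is a polynomial in $T^2$ of degree less than $\tau$. Homogenizing it to degree $\tau$ gives $W$, and $W(1,0)=0$ as required. ∎

Fix a planar arc $(p_j)_{j\in B}$ in $F^3$ with $m=|B|\ge\tau+2$. Put
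$$L_j(z)=z\cdot p_j^{(2)},\qquad \ell_j=\{z:L_j(z)=0\},\qquad P_{ij}=P_{ji}=(p_i\times p_j)^{(2)}.$$
No three of the lines $\ell_j$ are concurrent, and $P_{ij}$ spans $\ell_i\cap\ell_j$. We need two elementary facts.

* **(G1)** A form of degree at most $m-2$ that vanishes at every $P_{ij}$ is zero, since it vanishes on all $m$ lines.
* **(G2)** Forms of equal degree on the lines $\ell_i$ that agree at the $P_{ij}$ are restrictions of one ternary form. To see this, add one line at a time. The error on the new line is divisible by the product of the earlier $L_i$, so it can be corrected.

Define two 3-dimensional codes,
$$X=\{(x\cdot p_j)_j:x\in F^3\},\qquad Z=\{(L_j(z))_j:z\in F^3\}.$$
We identify $x$ and $z$ with their words. Thus $Z$ consists of the squares of the words of $X$. Let $Z_i$ be the subspace of $Z$ vanishing at $i$.

**Definition.** A word $w\in F^B$ is a *lift* if for every $i\in B$ there is a form $\widehat w_i$ of degree $\tau$ on $\ell_i$ with $\widehat w_i(P_{ij})=w_j$ for all $j\ne i$. Such a form is unique. Let $\mathcal L$ be the space of lifts.

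**Lemma 4.** *Let $C$ be an MDS code of dimension $k\ge3$ with coordinate set $A$. Let $|I|=k-3$, and let $B=A\setminus I$ index the projection of its arc from $I$. If $|B|\ge\tau+2$, then $C|_B\subseteq\mathcal L$. In particular, $X\subseteq\mathcal L$ always holds.*

*Proof.* Fix $i\in B$ and put $S=I\cup\{i\}$. In a suitable basis of $\ell_i$, the coordinates of $P_{ij}$ are the squares of the coordinates of the $j$-th column in $F^k/\langle S\rangle$. The code $C$ is spanned by words vanishing on $S\setminus\{s\}$, for $s\in S$. For such a word, apply Lemma 3 to the projection from $S\setminus\{s\}$, with $s$ as the distinguished point. ∎

Put
$$e=m-\tau-3,\qquad D_{ij}=\prod_{h\ne i,j}L_h(P_{ij}).$$
Since $L_h(P_{ij})=\det(p_i,p_j,p_h)^2$, Lagrange interpolation on $\ell_i$ gives
$$\sum_{j\ne i}\frac{f(P_{ij})}{D_{ij}}=0\qquad\text{for every form $f$ of degree }m-3=\tau+e. \tag{2}$$

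Suppose $e\ge0$. For a ternary form $g$ of degree $e$, let $\lambda(g)$ be the alternating $B\times B$ matrix with off-diagonal entries $g(P_{ij})/D_{ij}$. By (2) and a dimension count, the $i$-th rows of these matrices are exactly the parity checks for the existence of $\widehat w_i$. Hence
$$\mathcal L^\perp\text{ is spanned by the rows of the matrices }\lambda(g). \tag{3}$$

## 4. The alternating form

For $c,c'\in\mathcal L$ and $z\in\ell_i$, put
$$\theta_z(c,c')=c_i\,\widehat{c'}_i(z)+c'_i\,\widehat c_i(z). \tag{4}$$
At $z=P_{ij}$ this equals $c_ic'_j+c_jc'_i$, which is symmetric in $i$ and $j$. By (G1) and (G2), these expressions extend uniquely to an alternating bilinear form $\theta$ on $\mathcal L$ whose values are ternary forms of degree $\tau$.

Since $P_{ij}^{(\tau)}=p_i\times p_j$, (G1) gives
$$\theta_z(x,x')=\det(x,x',z^{(\tau)})\qquad(x,x'\in X). \tag{5}$$

Let $x_1,x_2,x_3$ be the standard basis of $X$. For a lift $w$, the Pfaffian of $\theta$ on $x_1,x_2,x_3,w$ is
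$$\Pi(w)=\sum_{a=1}^3z_a^\tau\,\theta_z(x_a,w).$$
It has degree $q$ and is linear in $w$.

**Lemma 5.** *(a) $\Pi(w)=0$ if and only if $w\in X$.*

*(b) The Pfaffian of $\theta$ on any $2s$ lifts is divisible by $L_i^{s-1}$. It is divisible by $L_i^s$ if all these lifts vanish at $i$.*

*Proof.* (a) Clearly $\Pi(X)=0$. Suppose $\Pi(w)=0$. Then $(\theta_z(x_a,w))_a$ is a syzygy of the regular sequence $z_1^\tau,z_2^\tau,z_3^\tau$ with entries of degree $\tau$. So it equals $x\times z^{(\tau)}$ for a constant $x\in F^3$. By (5), $w'=w+x$ satisfies $\theta(X,w')=0$. Evaluating at $P_{ij}$ gives $w'_ip_j+w'_jp_i=0$, so $w'=0$.

(b) After a change of basis, all but one of the lifts vanish at $i$. By (4), $L_i$ divides $\theta(c,c')$ whenever $c_i=c'_i=0$. Each term of the Pfaffian contains at least $s-1$ such factors, and it contains $s$ of them in the second case. ∎

**Proposition 6.** *Suppose $d=\dim\mathcal L\ge4$, and put $\delta_0=q+4-m-d$.*

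*(a) $\delta_0\ge0$.*

*(b) If $e\ge\delta_0$, then for all $i\in B$ and $j\ge0$, the space $\mathcal LZ_i^{\,j}$ restricted to $B\setminus\{i\}$ has dimension at most $q+4-m+4j$.*

*(c) If $\delta_0=0$ and $e\ge0$, then $U=\{u\in F^B:uZ\subseteq\mathcal L\}$ has dimension exactly $d-4$. Moreover, $\theta_z(uz,\cdot)=0$ identically in $z$ for every $u\in U$.*

*Proof.* Choose an information set $T\subseteq B$ for $\mathcal L$, and use the corresponding systematic basis. Put $R=\prod_{j\in B}L_j$. For $J\subseteq T$ with $|J|=2s$, the principal Pfaffian $\mathrm{Pf}_J$ has degree $s\tau$. By Lemma 5(b),
$$R^{s-1}\prod_{j\in T\setminus J}L_j\ \text{ divides }\ \mathrm{Pf}_J. \tag{6}$$

(a) By Lemma 5(a), $\theta$ has rank at least $4$ over $F(z)$. So some $\mathrm{Pf}_J$ with $|J|=4$ is nonzero, and (6) gives $q\ge m+d-4$.

(b) A nonzero Pfaffian with $|J|=6$ would give $3\tau\ge2m+d-6$, that is, $e<\delta_0$. Hence $\theta$ has rank exactly $4$. Its image in $\mathcal L^*\otimes F(z)$ therefore has Plücker vector $G=(\mathrm{Pf}_J/R)_{|J|=4}$, of degree $q-m$.

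Divide $G$ by the largest possible power of $L_i$ and restrict it to $\ell_i$. The result defines a rank 4 subbundle $\mathcal V\subseteq\mathcal L^*\otimes\mathcal O_{\ell_i}$ with $\deg\mathcal V^*\le q-m$. The identities $G\wedge\theta(c,\cdot)=0$ persist under this restriction. Apply them with (4), first for a nonzero $c\in X$ with $c_i=0$, and then for a $c$ with $c_i=1$. They show that $\mathcal V_z$ contains the functionals $w\mapsto w_i$ and $w\mapsto\widehat w_i(z)$.

Thus $\mathcal V$ contains evaluation at $h$ in its fibre over $P_{ih}$. Every word of $\mathcal LZ_i^{\,j}$ on $B\setminus\{i\}$ is therefore obtained by evaluating a section of $\mathcal V^*(j)$. Since $\mathcal V^*$ is globally generated,
$$h^0(\mathcal V^*(j))=\deg\mathcal V^*+4(j+1)\le q+4-m+4j.$$

(c) The rank is again $4$. Now (6) forces $\mathrm{Pf}_J=\gamma_JR\prod_{j\in T\setminus J}L_j$ for $|J|=4$, with constants $\gamma_J$. A vector $(c_j)_{j\in T}$ over $F(z)$ lies in $\ker\theta$ exactly when its contraction with $G$ vanishes. This condition reads
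$$\sum_{j\in T\setminus J_0}\gamma_{J_0\cup\{j\}}\,\frac{c_j}{L_j}=0\qquad\text{for all 3-subsets }J_0\subseteq T.$$
The system has constant coefficients in the unknowns $c_j/L_j$. So $\ker\theta$ is spanned by the vectors $(u_jL_j)_{j\in T}$, where $u$ ranges over a subspace $U_T\subseteq F^T$ of dimension $d-4$.

For $u\in U_T$, let $c(z)\in\mathcal L$ have coordinates $u_jL_j(z)$ on $T$. Given $i\in B$, pair $c(z)$ with a nonzero $x\in X$ vanishing at $i$. By (4), the linear form $c(z)_i$ vanishes on $\ell_i$. So it equals $u_iL_i(z)$ for some $u_i$, and $u$ extends to an element of $U$.

Conversely, let $u\in U$. Then $\theta_z(uz,\cdot)$ has degree $\tau+1\le m-2$ and vanishes at every $P_{ij}$. It is therefore zero, so $u|_T\in U_T$. Finally, $u|_T$ determines every word $uz$, and hence determines $u$. ∎

Part (a) and Lemma 4 exclude $[q+2,k]$ MDS codes with $4\le k\le\tau+1$. With duality, this recovers the length bound of [7, 9].

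**Lemma 7.** *If $\mathcal L\ne X$ and a conic contains at least $\tau+2$ points of $B$, then it contains all of $B$.*

*Proof.* The conic $\Gamma$ is nonsingular and defined over $F$, because it contains five points of an arc. Let $B'$ be the part of $B$ on $\Gamma$, and suppose $\nu\in B\setminus B'$. If $\nu$ is not the nucleus of $\Gamma$, then $\tau+1$ lines through $\nu$ cover $\Gamma(F)$. This gives $|B'|\le\tau+1$. So $\nu$ is the nucleus.

For each $b\in\Gamma(F)\setminus B'$, the arc $\Gamma(F)\setminus\{b\}$ is the projection of a twisted cubic from one of its points. By Lemma 4 it has a lift $w_b\notin X$. By Lemma 5, $\Pi(w_b)$ is a nonzero scalar multiple of $\prod_{b'\in\Gamma(F)\setminus\{b\}}L_{b'}$. These products are linearly independent even on $\ell_\nu$, because $\Gamma(F)\cup\{\nu\}$ is an arc.

By (G1), restricting lifts to $B'$ does not change $\theta$ or $\Pi$. By Proposition 6(a), the lifts of $B'$ modulo $X$ have dimension at most $q+1-|B'|$. So the $w_b$ span them.

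Now take $w\in\mathcal L\setminus X$. Then $\Pi(w)$ is a nonzero combination of the $\Pi(w_b)$, so it does not vanish on $\ell_\nu$. This contradicts Lemma 5(b). ∎

## 5. Proof of Theorem 1

We need an elementary statement in the spirit of the Vosper theorem for codes [12].

**Lemma 8.** *Let $D$ be an MDS code of dimension $k\ge2$ and length $N\ge k+2$. Let $f,g$ be words with no common zero, all of whose nontrivial combinations have weight at least $2$. If $\dim(Df+Dg)\le k+1$, then $D$ is GRS with evaluation points $(f_j:g_j)$.*

*Proof.* Extend scalars and change basis so that $g$ has no zero. Put $\psi=f/g$. The words $c\in D$ with $\psi c\in D$ form a subspace of codimension at most one. Hence some $c\ne0$ has $c,\psi c,\dots,\psi^{k-1}c\in D$. If these words are independent, we are done.

Otherwise $D$ contains an eigenvector of multiplication by $\psi$. After subtracting the eigenvalue, $\psi$ vanishes on the support of that word, so $\mathrm{wt}(\psi)\le k-1$. Then $\psi D$ consists of all words supported in the support of $\psi$. Thus
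$$\dim(D+\psi D)=\min\{N,\,k+\mathrm{wt}(\psi)\}\ge k+2,$$
a contradiction. ∎

Let $C$ be a $[q+1,k]$ MDS code with coordinate set $A$. By duality and (Q3), we may assume $6\le k\le\tau$. Fix a $(k-3)$-set $I$ and put $B=A\setminus I$. By (Q2), it suffices to prove that the planar arc $B$ lies on a conic.

Here
$$m=q+4-k=k+2e+2,\qquad e=\tau+1-k\ge1.$$
Lemma 4 and Proposition 6 give $\mathcal L=C|_B$, $\delta_0=0$ and $\dim U=k-4$. The code $X$ consists of the restrictions of the codewords vanishing on $I$.

### 5.1 The case $e=1$

The space $Y=\mathcal L^\perp$ has dimension $4$. The map $g\mapsto\lambda(g)$ embeds the space of linear forms in $\Lambda^2Y$. The row space of $\lambda(L_j)$ consists of words vanishing at $j$, so it is a proper subspace of the MDS code $Y$. Thus the quadratic form $g\mapsto\mathrm{Pf}\,\lambda(g)$ vanishes at every $L_j$. If this form is nonzero, then $B$ lies on a conic.

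If it is zero, we have a linear space of decomposable bivectors. Either they all lie in $\Lambda^2Y'$ for a 3-dimensional $Y'\subset Y$, or they have a common factor $y\ne0$. The first alternative contradicts (3). In the second, $y$ lies in the row space of every $\lambda(L_j)$, so $y=0$. This settles $e=1$.

From now on let $e\ge2$, and suppose that $B$ lies on no conic. By Lemma 7,
$$\text{no conic contains $m-3$ points of }B. \tag{7}$$

For a $(k-2)$-set $S\subset A$, let $Z_S$ be the 2-dimensional space of squares of codewords vanishing on $S$. Call $S$ *thin* if $\dim CZ_S\le k+2$. Call $i\in B$ thin if $I\cup\{i\}$ is thin. Note that $Z_{I\cup\{i\}}=Z_i$.

### 5.2 All but at most two points of $B$ are thin

For a $(k-2)$-set $S$, put
$$U_S=\{u\in F^{A\setminus S}:uZ_S\subseteq C|_{A\setminus S}\}.$$
Each word $uz$ extends uniquely to a codeword. Taking its value at $s\in S$ defines a linear map $\rho_s:U_S\to Z_S^*$.

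Apply Proposition 6(c) to the projection from $S\setminus\{s\}$. The resulting $(k-4)$-dimensional space contains no word of weight one, so it restricts injectively into $\ker\rho_s$. If $S$ is not thin, then $\dim U_S\le k-3$ by (1). In that case every $\rho_s$ has rank at most one.

Suppose three points of $B$ are not thin. For $l\in I$, $u\in U$ and $z\in Z$, let $M_l(u,z)$ be the value at $l$ of the codeword extending $uz$. By the preceding paragraph, the subspace $\{z:M_l(U,z)=0\}$ meets three nonconcurrent lines $\ell_i$. It therefore has dimension at least two. So
$$M_l(u,z)=u_l\,\bigl(z\cdot p_l^{(2)}\bigr)$$
for a linear functional $u\mapsto u_l$ on $U$ and a nonzero vector $p_l\in F^3$.

**Claim.** *If $u\in U$ and $x\in F^3$ are nonzero and $u_l\,(x\cdot p_l)=0$ for all $l\in I$, then $u=\kappa x^{q-2}$ as words on $B$, with $\kappa\ne0$.*

Put $z=x^{(2)}$. The codeword extending $uz$ vanishes on $I$, so $uz\in X$. It also lies in $\ker\theta_z$. By (5), $ux^2=\kappa x$ for some $\kappa$. It remains to show that $u_j=0$ wherever the word $x$ vanishes.

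Differentiate the identity $\theta_z(uz,x')=0$, for $x'\in X$, at this $z$ in a direction $z'$. By (5), the restriction of $\theta$ to $X$ has zero derivative. Hence $\theta_z(uz',X)=0$ for all $z'$. If $x$ vanishes at $j$, then $z\in\ell_j$. Since $\theta_z|_X\ne0$, (4) provides an $x'\in X$ with $x'_j=0$ and $\widehat{x'}_j(z)\ne0$. Applying (4) again gives $u_jL_j(z')=0$ for all $z'$. So $u_j=0$, which proves the claim.

In the claim, $u$ determines $x$ up to a scalar. Consequently, every nonzero $u\in U$ has $u_l\ne0$ for at least two $l\in I$.

Fix $l_1,l_2,l_3\in I$. Since $\dim U=|I|-1$, there is a 2-dimensional subspace of $U$ on which all the other $u_l$ vanish. For $a=1,2,3$, choose a nonzero $u^a$ in it with $u^a_{l_a}=0$. These three words are pairwise independent, so they satisfy a linear relation with nonzero coefficients. The claim applies to each of them. After scaling, we obtain pairwise independent $\xi_1,\xi_2,\xi_3\in X$ with
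$$\xi_1^{q-2}+\xi_2^{q-2}+\xi_3^{q-2}=0\quad\text{on }B.$$

Every point at which no $\xi_a$ vanishes lies on the conic $\xi_1\xi_2+\xi_1\xi_3+\xi_2\xi_3=0$. There are at least $m-6\ge5$ such points, so the conic is nonsingular and the $\xi_a$ are independent. If $\xi_1=0$ at a point of $B$, then $\xi_2=\xi_3$ there, and these two equations determine the point. The same holds for $\xi_2$ and $\xi_3$. So the conic misses at most three points of $B$, contradicting (7).

### 5.3 Three thin points

For $T\subseteq B$, let $Q_T\subseteq Z^2$ be the space of quadratic forms vanishing on $T$. Let $1,2,3$ be thin points. Put $B'=B\setminus\{1,2,3\}$ and $C'=C|_{B'}$. We show that
$$\dim C'Q_{123}\le k+2. \tag{8}$$

Choose a basis $z_1,z_2,z_3$ of $Z$ such that $z_a$ vanishes on $\{1,2,3\}\setminus\{a\}$. These words have no zero on $B'$. Put $V_a=C'/z_a$. Thinness gives $\dim(V_a+V_b)\le k+2$, and hence $\dim(V_a\cap V_b)\ge k-2$.

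Let $u\in V_1\cap V_2\cap V_3$. Each $uz$ extends to a word $c(z)\in\mathcal L$. Its coordinates at $1,2,3$ are linear forms $f_1(z),f_2(z),f_3(z)$. For $i\in B'$, apply (2) on $\ell_i$ to the form $L_3(z)^{e-1}\,\widehat{c(z)}_i(z)$. Only the terms $j=1,2$ survive.

It follows that row $1$ of $\lambda(f_1L_3^{e-1})$ and row $2$ of $\lambda(f_2L_3^{e-1})$ agree on $B'$. Both lie in $\mathcal L^\perp$, whose minimum weight is $k+1>3$, so they are equal. Comparing coordinate $2$ gives $f_1(P_{12})=0$. Likewise $f_1(P_{13})=0$, so $f_1$ is a multiple of $L_1$. The same holds for $f_2$ and $f_3$. Thus $u$ extends to an element of $U$, and
$$\dim(V_1\cap V_2\cap V_3)\le k-4.$$

Therefore $(V_1\cap V_3)+(V_2\cap V_3)$ has dimension at least $2(k-2)-(k-4)=k$. So $V_3\subseteq V_1+V_2$. Since $C'Q_{123}=z_1z_2z_3(V_1+V_2+V_3)$, this proves (8).

### 5.4 The case $e\ge3$

Take five thin points. For any four of them, say $1,2,3,4$, the space $C'Q_{1234}$ lies in the proper subspace of $C'Q_{123}$ vanishing at $4$. By (8), it has dimension at most $k+1$. By (7) and Lemma 8, $C$ is GRS on $B\setminus\{1,2,3,4\}$, with evaluation points given by the pencil $Q_{1234}$. The parameter of this pencil at a point $j$ is the cross-ratio of the four lines joining $j$ to $1,2,3,4$. Here we work in the plane of the points $p_j^{(2)}$.

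For each of the remaining $m-5\ge k+3$ points $j$, normalize the five lines joining $j$ to the chosen points to be $\infty,0,1,s_j,t_j$. The five cross-ratios are
$$s,\qquad t,\qquad \frac st,\qquad\frac{s+1}{t+1},\qquad\frac{t(s+1)}{s(t+1)}.$$
By uniqueness of evaluation points, the $s_j$ are distinct, and all five cross-ratios are Möbius functions of $s$ on these points.

Write $t=M(s)$. The last three expressions are then rational functions of $s$ of degree at most $2$. Each agrees with a Möbius function at nine or more points, so each has degree exactly $1$. For $s/M(s)$, this means that $M$ fixes exactly one of $0,\infty$. In the same way, $M$ fixes exactly one of $1,\infty$ and exactly one of $0,1$. These three conditions are inconsistent.

### 5.5 The case $e=2$

Let $1\in B$ be any thin point. Put $S=I\cup\{1\}$ and $Y_S=(C|_{A\setminus S})^\perp$, which has dimension $5$. We first show that
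$$Y_S=y\,Z_SZ\quad\text{for a word $y$ with no zero on }A\setminus S. \tag{9}$$

Choose further thin points $2,3,4$. The code $C'$ of §5.3 has length $k+3$. By (8), some $y\ne0$ satisfies $yQ_{123}\subseteq C'^\perp$. The code $C'^\perp$ is MDS of dimension $3$ and contains $yz_1z_2$, so $y$ has at most two zeros. By (7), multiplication by $y$ is injective on $Q_{123}$. Hence $yQ_{123}=C'^\perp$, and $y$ has no zero.

Repeat this for the triples $124$ and $134$. In all three cases, $yQ_{1234}$ is the 2-dimensional MDS code dual to $C|_{B\setminus\{1,2,3,4\}}$. Only constant words multiply that code into itself. So, after scaling, the three words $y$ are restrictions of one word on $B\setminus\{1\}$. Since
$$Q_{123}+Q_{124}+Q_{134}=Q_1=Z_SZ$$
has dimension $5$, (9) follows.

At most one $i\in B$ has $\dim CZ_i\le k+1$. Indeed, if there were two, Lemma 8 would make their pencil coordinates Möbius functions of each other on the other $m-2$ points. That is the equation of a conic, contrary to (7).

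So choose the point $1$ with $\dim CZ_S=k+2$. There are at least $m-3$ choices. By (1), $\dim U_S=k-2$. Since $(Y_SZ_S)^\perp=U_S$ and $|A\setminus S|=k+5$, we get $\dim Y_SZ_S=7$. Now (1) and (9) give
$$\{v:vZ_S\subseteq Y_S\}=yZ,\qquad\{v:vZ_S\subseteq yZ\}=\langle y\rangle.$$
Thus $Y_S$ and $Z_S$ determine $Z|_{A\setminus S}$.

This argument applies to every $(k-3)$-subset of $S$ whose projection lies on no conic, since thinness depends only on $S$. Different subsets give different spaces $Z|_{A\setminus S}$, because restriction to $A\setminus S$ is injective on $C$. So $I$ is the only such subset.

Hence the projections from all the sets $S\setminus\{l\}$, $l\in I$, lie on conics. By (Q2), the projection of the whole arc from the point $1$ lies on a normal rational curve. This holds for at least two choices of that point. By (Q2) again, the arc itself lies on a normal rational curve. Then $B$ lies on a conic, a contradiction.

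This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

Put $\delta=q+1-n$. Fix a $(k-3)$-set $I$ and put $B=A\setminus I$. Then
$$q+4-m=k+\delta,\qquad e=\tau+1-\delta-k,\qquad m=k+2e+\delta+2.$$
Lemma 4 and Proposition 6(a) give $0\le\delta_0\le\delta$. By Theorem 1 we may assume $\delta\ge1$. The hypothesis then gives
$$k\ge10^6\delta,\qquad e\ge\sqrt q+(10^6-1)\delta.$$
As before, it suffices to show that $B$ lies on a conic. We work in the plane of the points $p_j^{(2)}$ and extend scalars to $\overline F$.

Choose two points $1,2\in B$. Restrict all words, including those of $C$, to $B_0=B\setminus\{1,2\}$. Take affine coordinates $(b,b')$ in which the points $1$ and $2$ are at infinity, on the lines $b=\text{const}$ and $b'=\text{const}$ respectively. Put
$$E_j=\langle1,b,\dots,b^j\rangle,\qquad E'_j=\langle1,b',\dots,b'^j\rangle.$$
Proposition 6(b) and the definition of a lift give
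$$\dim CE_j,\ \dim CE'_j\ \le\ \min\{k+\delta+4j,\ \tau+j+1\}. \tag{10}$$

We also need a lower bound. If $W\subseteq C$ has codimension $\kappa<k$, and $D$ is a space of words containing the all-one word, then
$$\dim WD\ \ge\ k+\min\{\dim D,\,2e\}-3\kappa-1. \tag{11}$$
To prove it, choose a set $T$ of $\min\{\dim D,2e\}$ coordinates on which $D$ has full rank, and a disjoint set $T'$ of size $k-\kappa-1$. Some nonzero $w\in W$ vanishes on $T'$, and it has at most $\kappa$ other zeros. The restriction of $WD$ to $T'$ has rank at least $|T'|-\kappa$. Its kernel contains $wD$, which has dimension at least $|T|-\kappa$. Adding these two bounds gives (11).

**Step 1: a subspace with small growth.** We use Petridis's argument [13] in linear form. Put $J=400\delta$, and choose $W\subseteq C$ minimizing $\dim WE_J-2\dim W$. Comparison with $C$, using (10), shows that $W$ has codimension at most $5J$.

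Let $D$ be a space of words and $v$ a word with no zero. Put $W'=\{w\in W:wv\in WD\}$. Then $W'E_Jv\subseteq WE_JD$. By minimality,
$$\begin{aligned}\dim WE_J(D+\langle v\rangle)-\dim WE_JD&\le\dim WE_J-\dim W'E_J\\&\le2(\dim W-\dim W')\\&=2\bigl(\dim W(D+\langle v\rangle)-\dim WD\bigr).\end{aligned}$$
Build $E'_J$ from $\langle1\rangle$ by adjoining words with no zero, and sum these inequalities. We obtain
$$\dim WE_JE'_J\le\dim WE_J+2(\dim WE'_J-\dim W)\le k+25J. \tag{12}$$

**Step 2: a curve of bounded degree.** Let $P$ be the space of words given by polynomials in $b,b'$ of degree at most $J$. By (11) and (12), $\dim P\le41J$.

Suppose such a polynomial $f$ vanishes at $r$ points of $B_0$ and is nonzero at the other $r'$ points. Restrict $WP$ to the zeros of $f$. The kernel contains $Wf$, so
$$\min(k,r)+\min(k,r')-10J\le\dim WP\le k+25J.$$
Since $r+r'\ge k+2e$, either $r\le35J$ or $r'\le35J$.

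Because $\binom{J/2+2}2>41J$, some nonzero polynomial of degree at most $J/2$ vanishes on $B_0$. Let $f\ne0$ have the least degree $\Delta$ among polynomials that vanish at all but at most $35J$ points of $B_0$. It has $r\ge k+2e-35J$ zeros there. By the dichotomy above and minimality, $f$ is irreducible. Minimality also gives $\binom{\Delta+1}2\le41J$, so $\Delta^2<r$.

Put $j=\min\{J,\lfloor(r-1)/\Delta\rfloor\}$, so that $j\ge\Delta$. By Bézout's theorem, every polynomial of degree at most $j$ that vanishes on $B_0$ is a multiple of $f$. Hence
$$41J\ge\binom{j+2}2-\binom{j-\Delta+2}2\ge\frac{\Delta j}2.$$
If $j<J$, then $\Delta j\ge r-\Delta>82J$, which is impossible. So $j=J$ and $\Delta\le82$.

**Step 3: the degree is at most three.** Let $\mu$ be the degree of $f$ in $b'$, and suppose $\mu\ge3$. By (10), the subspace
$$W_1=\{c\in C:cE'_{\mu-1}\subseteq C\}$$
has codimension at most $(\mu-1)(\delta+4\mu)\le27000\,\delta$.

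Put $j=\lfloor2e/\mu\rfloor-1$ and $D=E_jE'_{\mu-1}$. A nonzero polynomial of bidegree at most $(j,\mu-1)$ is coprime to $f$. By Bézout's theorem on $\mathbb P^1\times\mathbb P^1$, it shares at most $\mu j+82^2<r$ zeros with $f$. Hence $\dim D=\mu(j+1)\ge2e-82$.

Since $W_1D\subseteq CE_j$, (10) and (11) give
$$k+2e-83-81000\,\delta\ \le\ \tau+j+1\ \le\ k+e+\delta+\tfrac23e.$$
This forces $e<250000\,\delta$, a contradiction. So $\mu\le2$. Equivalently, the point $1$ has multiplicity at least $\Delta-2$ on the projective curve $\Gamma$ defined by $f$.

By Bézout's theorem, $\Gamma$ does not depend on the choice of the points $1$ and $2$. So every point of $B$ has multiplicity at least $\Delta-2$ on $\Gamma$. An irreducible curve of degree $\Delta$ has fewer than $\Delta^2$ singular points. Therefore $\Delta\le3$.

**Step 4: conclusion.** The curve $\Gamma$ is defined over $F$, since it has more than $\Delta^2$ rational points. It is not a line, since $B$ is an arc.

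Suppose $\Delta=3$. Then all of $B$ lies on $\Gamma$. The smooth $F$-points of $\Gamma$ form a group of order at most $q+1+2\sqrt q$. Three of them are collinear exactly when their sum is a fixed element $\gamma$.

Let $T$ be the set of smooth points in $B$, so $|T|\ge m-1$. Choose $a\in T$ such that $2x=\gamma-a$ has at most four solutions. This excludes at most one $a$, and only for a cuspidal cubic. Since $B$ is an arc, the injection $x\mapsto\gamma-a-x$ sends all but at most six elements of $T$ outside $T$. Hence
$$2(m-1)-6\le q+1+2\sqrt q.$$
This gives $e<\sqrt q+2$, a contradiction.

So $\Gamma$ is a conic. It contains at least $m-2-35J\ge\tau+2$ points of $B$, and Lemma 7 shows that it contains all of them. Since $I$ was arbitrary, (Q2) shows that $C$ is GRS. ∎

## References

1. S. Ball, On sets of vectors of a finite vector space in which every subset of basis size is a basis, *J. Eur. Math. Soc.* 14 (2012).
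2. S. Ball and M. Lavrauw, Arcs in finite projective spaces, *EMS Surv. Math. Sci.* 6 (2019); arXiv:1908.10772.
3. P. Beelen, S. Puchinger and J. Rosenkilde, Twisted Reed–Solomon codes, arXiv:2107.06945.
4. A. A. Bruen, J. A. Thas and A. Blokhuis, On M.D.S. codes, arcs in PG(n,q) with q even, and a solution of three fundamental problems of B. Segre, *Invent. Math.* 92 (1988).
5. L. R. A. Casse and D. G. Glynn, The solution to Beniamino Segre's problem $I_{r,q}$, $r=3$, $q=2^h$, *Geom. Dedicata* 13 (1982).
6. L. R. A. Casse and D. G. Glynn, On the uniqueness of $(q+1)_4$-arcs of PG(4,q), $q=2^h$, $h\ge3$, *Discrete Math.* 48 (1984).
7. B. Chen and J. Huang, On the MDS conjecture in even characteristic, arXiv:2610.28208.
8. X. Fan, A linear-in-$q$ range of dimensions for the MDS conjecture over $\mathbb F_q$ in odd characteristic, arXiv:2610.03740.
9. Kumar, The MDS conjecture over finite fields of even order, report (2026), as described in [7].
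10. H. Kaneta and T. Maruta, An elementary proof and an extension of Thas' theorem on k-arcs, *Math. Proc. Cambridge Philos. Soc.* 105 (1989).
11. T. Maruta and H. Kaneta, On the uniqueness of $(q+1)_5$-arcs of PG(5,q), $q=2^h$, $h\ge4$, *Math. Proc. Cambridge Philos. Soc.* 110 (1991).
12. D. Mirandola and G. Zémor, Critical pairs for the product Singleton bound, *IEEE Trans. Inform. Theory* 61 (2015).
13. G. Petridis, New proofs of Plünnecke-type estimates for product sets in groups, *Combinatorica* 32 (2012).
14. D. G. Glynn, The non-classical 10-arc of PG(4,9), *Discrete Math.* 59 (1986).
15. B. Segre, Curve razionali normali e k-archi negli spazi finiti, *Ann. Mat. Pura Appl.* 39 (1955).
16. B. Segre, Introduction to Galois geometries, *Atti Accad. Naz. Lincei Mem.* 8 (1967).
17. L. Storme and J. A. Thas, M.D.S. codes and arcs in PG(n,q) with q even: an improvement of the bounds of Bruen, Thas, and Blokhuis, *J. Combin. Theory Ser. A* 62 (1993).
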